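\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\hp}{{\mathcal P}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\Fol}{\operatorname{Fol}}
\DeclareMathOperator{\ocap}{cap}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\tow}{tow}

\begin{document}

\title{The uniform Rokhlin property and F\o lner functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
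We study Rokhlin towers for free actions of finitely generated amenable groups on compact metrizable spaces. We prove that the marker property implies the uniform Rokhlin property when the group has subexponential growth, or when its F\o lner function is bounded by an iterated exponential. For these groups this answers a question of Naryshkin. As an application, a free minimal action of such a group has the small boundary property exactly when its mean dimension is zero.
\end{abstract}

\maketitle

\section{Introduction}

Niu's \emph{uniform Rokhlin property} (URP) \cite{Niu22} is a topological counterpart of the Ornstein--Weiss lemma. It asks for open towers with F\o lner shapes which cover the space, up to a set that is small for all invariant measures at once. For a free action $G\acts X$ of an amenable group on a compact metrizable space, it is now known that:
\begin{itemize}
\item[(1)] The action has the small boundary property if and only if it has the URP and mean dimension zero (\cite{KS20, Niu22}; see the introduction of \cite{Nar24}).
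\item[(2)] Suppose the action is minimal and has both the URP and dynamical comparison. Then $C(X)\rtimes G$ is $\mathcal Z$-stable if the mean dimension is zero \cite{Niu21}. Its radius of comparison is half the mean dimension (\cite{EN26}, following \cite{OAI26} for $\Z$). The system embeds into $([0,1]^m)^G$ if its mean dimension is less than $m/2$ \cite{Nar24}.
\end{itemize}
One would therefore like to know which actions have the URP. A necessary condition is the \emph{marker property}, which every free minimal action has. It is sufficient for $\Z^m$, by the tiling methods of Lindenstrauss \cite{Lin99} and of Gutman, Lindenstrauss, and Tsukamoto \cite{GLT16}. Naryshkin \cite{Nar24} proved that it is sufficient for all groups with finite conjugacy classes. For general amenable groups, Kerr and Szab\'o \cite{KS20} obtained the URP on finite-dimensional spaces, and Glasner and Liu \cite{GL26} recently added comparison in that setting.

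In infinite dimensions the obstacle is that a translate of a marker set need not be a marker set of the same scale. Naryshkin asked whether the marker property, or minimality, implies the URP for groups with an infinite conjugacy class, and he suspected that the marker property is strictly weaker. (The problem is in the introduction of \cite{Nar24}, stated for a condition which is shown there to be equivalent to the URP.)

Our main result shows that there is no gap for a very large class of groups. Below, $\Fol$ is the F\o lner function and $\log^*$ is the iterated logarithm; see Section 2.

\begin{thm}\label{thm:1-1} (Theorem \ref{thm:main})
Let $G$ be an infinite finitely generated amenable group. Suppose one of the following holds:
\begin{enumerate}
\item[(1)] $G$ has subexponential growth,
\item[(2)] $\displaystyle\liminf_{n\to\infty}\frac{\log^*\Fol(n)}{\log\log n}=0$.
\end{enumerate}
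Then every free action of $G$ on a compact metrizable space with the marker property has the URP. In particular, every free minimal action of $G$ has the URP.
\end{thm}

Condition (2) holds whenever $\Fol(n)\le\exp(\exp(\cdots\exp(n)\cdots))$ for a fixed number of exponentials. It fails only if, for some $c>0$ and all large $n$, $\Fol(n)$ exceeds a tower of exponentials of height $c\log\log n$. Together with the results quoted above, and R\o rdam's theorem that $\mathcal Z$-stability implies strict comparison \cite{Ror04}, the theorem gives the following.

\begin{cor}
Let $G$ be as in Theorem \ref{thm:1-1}, and let $G\acts X$ be a free minimal action on a compact metrizable space. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $\mdim(G\acts X)=0$.
\item[(ii)] The action has the small boundary property.
\end{enumerate}
If the action has dynamical comparison, then these are also equivalent to $\mathcal Z$-stability of $C(X)\rtimes G$, and the radius of comparison of $C(X)\rtimes G$ equals $\frac12\mdim(G\acts X)$.
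\end{cor}

We do not settle Naryshkin's question for all amenable groups. Our proof says nothing about groups which are not finitely generated, or about groups for which both (1) and (2) fail. Remark \ref{rem:limit} explains where it stops.

Part of the method resembles an observation of Liao \cite[Proposition 5.1]{Lia17}, which he traces to Nakamura \cite{Nak99}. Towers for a $\Z^m$-action can be obtained by multiplying towers for the single generators, provided each is almost fixed by the other generators. We use a similar but triangular condition, in which the generators are replaced by conjugates of one element $k\in G$. We go through the conjugates in order, and add a tower for a conjugate only if it almost fixes all the towers added before. If it does not, the earlier towers already detect it. The towers that are added multiply, so that $J$ of them distinguish $2^J$ points of an orbit. The geometry of $G$ limits how often this can happen. Hence few towers are needed, and a general position argument removes their boundaries.

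The paper is organized as follows. Section 2 contains definitions and the general position lemma. In Section 3 we show that the URP follows once $x$ can be told apart from $kx$ by functions of small support. Section 4 constructs the almost fixed towers and treats groups of subexponential growth. Section 5 proves an isoperimetric inequality, which is used in Section 6 to finish the proof of Theorem \ref{thm:1-1}. Section 7 gives examples.

\section{Preliminaries}

Throughout, $G$ is a countably infinite amenable group acting freely on a compact metrizable space $X$, and $\mu$ denotes an invariant Borel probability measure. For a bounded Borel function $f\geq0$ put $\ocap(f)=\sup_\mu\int f\,d\mu$, and write $\ocap(A)=\ocap(1_A)$. The invariant measures form a compact set, so Dini's argument gives
\begin{equation}\label{eq:dini}
\ocap(f_n)\to\ocap(f)\quad\text{if the $f_n$ are upper semicontinuous and $f_n\downarrow f$.}
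\end{equation}

\begin{defn} (\cite{Niu22, Nar24})
A \emph{castle} is a finite family of pairs $(T_a,V_a)$, with $T_a\subseteq G$ finite and $V_a\subseteq X$ open, such that the sets $gV_a$, for all $a$ and $g\in T_a$, are pairwise disjoint. The action has the \emph{URP} if for every finite $K\subseteq G$ and $\e>0$ there is a castle whose shapes $T_a$ are $(K,\e)$-invariant and which satisfies $\ocap(X\setminus\bigcup_aT_aV_a)<\e$.

The action has the \emph{marker property} if for every finite $\Lambda\subseteq G$ there is an open set $U$ such that $GU=X$ and the sets $\lambda U$ $(\lambda\in\Lambda)$ are pairwise disjoint.
\end{defn}

Given such a set $U$, compactness provides a continuous $u:X\to[0,1]$, vanishing off $U$, such that finitely many translates of $\{u=1\}$ cover $X$. We call $u$ a \emph{$\Lambda$-marker}. Note that $\ocap\{u>0\}\le1/|\Lambda|$.

We use one result from the literature in the proof of the main theorem.

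\begin{thm}\label{thm:KS} (\cite{KS20})
Every free action of $G$ on a zero-dimensional compact metrizable space has the URP.
\end{thm}

When $G$ is finitely generated, we fix a finite symmetric generating set $S$ containing $e$. We write $|g|$ for the word length and $B_r$ for the ball of radius $r$. The \emph{F\o lner function} $\Fol(n)$ is the least cardinality of a nonempty finite set $F\subseteq G$ with $|sF\setminus F|\le|F|/n$ for all $s\in S$. Put $\tow(0)=1$ and $\tow(j+1)=2^{\tow(j)}$, and let $\log^*m$ be the least $j$ with $\tow(j)\ge m$.

\begin{defn}
A \emph{record} is a finite family $\Phi$ of continuous functions $X\to[0,1]$. Its \emph{weight} is
$$
\wt(\Phi)=\ocap\Big(\sum_{\varphi\in\Phi}1_{\{\varphi>0\}}\Big).
$$
Let $\pi_\Phi(x)=(\varphi(gx))_{\varphi\in\Phi,\,g\in G}$. We say that $\Phi$ \emph{separates} $x$ and $x'$ if $\pi_\Phi(x)\ne\pi_\Phi(x')$. Continuous real functions, open sets and closed sets pulled back from the factor $\pi_\Phi(X)$ are called \emph{$\Phi$-functions}, \emph{$\Phi$-open} and \emph{$\Phi$-closed}.
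\end{defn}

By \eqref{eq:dini}, a $\Phi$-closed set of capacity less than $c$ has a $\Phi$-open neighborhood of capacity less than $c$.

The next lemma says that boundaries in the factor can be made as small as the weight, however many sets are involved. Perturbation arguments of this kind go back to \cite{Lin99}, where they are carried out along Rokhlin towers. We have no towers yet and use Hall's marriage theorem in their place.

\begin{lem}\label{lem:gp}
Let $\Phi$ be a record and $\delta>\wt(\Phi)$. Let $Z$ be a $\Phi$-closed set covered by $\Phi$-open sets $U_1,\dots,U_n$. Then there are $\Phi$-functions $f_1,\dots,f_n$ such that
\begin{enumerate}
\item[(i)] $\{f_i\ge0\}\subseteq U_i\quad(1\le i\le n)$,
\item[(ii)] $Z\subseteq\bigcup_i\{f_i>0\}$,
\item[(iii)] $\ocap\big(\sum_i1_{\{f_i=0\}}\big)<\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Shrink the cover to a $\Phi$-closed cover of $Z$. Take $\Phi$-functions equal to $1$ on the $i$-th closed set and to $-1$ off $U_i$. Any $\Phi$-functions at distance less than $1$ from these satisfy (i) and (ii). By the Stone--Weierstrass theorem we may take $f_i(x)=P_i(p(x))$, where the $P_i$ are polynomials and
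$$
p(x)=(\varphi(gx))_{\varphi\in\Phi,\,g\in E}\in\R^D
$$
for a finite set $E\subseteq G$. Choose a finite set $\Omega\subseteq G$ with $|E\Omega|\wt(\Phi)<\delta|\Omega|$. Let $\mathcal V$ be the space of $n$-tuples of polynomials of degree at most $m$, where $m$ is at least $|\Omega|$ and the degrees of the $P_i$. We claim that almost every tuple in $\mathcal V$ has the following property.
\begin{itemize}
\item[$(*)$] If $p_1,\dots,p_s\in\R^D$ are distinct and $s\le|\Omega|$, then the number of pairs $(a,i)$ with $P_i(p_a)=0$ is at most the number of distinct nonzero reals occurring as coordinates of the $p_a$.
\end{itemize}
Indeed, fix $s$, a number $v\le sD$, and a rule assigning to each coordinate of each $p_a$ either $0$ or one of the variables $t_1,\dots,t_v$. Fix also a set of more than $v$ pairs $(a,i)$. On the open set of $t\in\R^v$ where the points $p_a(t)$ are distinct, the corresponding equations $P_i(p_a(t))=0$ are linearly independent on $\mathcal V$, by interpolation. Their solutions in $\R^v\times\mathcal V$ thus form a manifold of dimension less than $\dim\mathcal V$, whose projection to $\mathcal V$ is null. There are finitely many choices, so the claim follows. After a small perturbation we may assume $(*)$.

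Fix $x\in X$, and consider the pairs $(p,i)$ with $p\in\{p(\omega x):\omega\in\Omega\}$ and $P_i(p)=0$. By $(*)$ and Hall's theorem, we can assign to these pairs distinct nonzero reals $t(p,i)$, with $t(p,i)$ a coordinate of $p$. Fix an index $(\varphi_{p,i},g_{p,i})$ at which this coordinate occurs. Now send each pair $(\omega,i)$ with $f_i(\omega x)=0$ to
$$
(\varphi_{p,i},\,g_{p,i}\,\omega)\in\Phi\times E\Omega,\qquad\text{where }p=p(\omega x).
$$
The image $(\varphi,\gamma)$ satisfies $\varphi(\gamma x)=t(p,i)>0$. It therefore determines $(p,i)$, then $g_{p,i}$, and then $\omega$. So the map is injective, and
$$
\sum_{\omega\in\Omega}\sum_i1_{\{f_i=0\}}(\omega x)\le\sum_{\gamma\in E\Omega}\sum_{\varphi\in\Phi}1_{\{\varphi>0\}}(\gamma x).
$$
Integrating against $\mu$ gives (iii).
\end{proof}

\begin{rem}\label{rem:round}
We use the lemma through two families of subsets of the $U_i$. The open sets
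$$
O_i=\{f_i>0\}\cap\bigcap_{j<i}\{f_j<0\}
$$
are pairwise disjoint, and they cover $Z$ up to a set of capacity less than $\delta$. The $\Phi$-closed sets
$$
C_i=\{f_i\ge0\}\cap\bigcap_{j<i}\{f_j\le0\}
$$
cover $\bigcup_i\{f_i>0\}$, and $\sum_i1_{C_i}\le1+\sum_i1_{\{f_i=0\}}$.
\end{rem}

\section{Sparse separation}

\begin{defn}
The action has \emph{sparse separation} if for every $k\in G\setminus\{e\}$ and $\e>0$ there is a record $\Phi$ such that
\begin{enumerate}
\item[(1)] $\wt(\Phi)<\e$,
\item[(2)] $\ocap\{x:\pi_\Phi(x)=\pi_\Phi(kx)\}<\e$.
\end{enumerate}
\end{defn}

The goal of this section is the following theorem, which holds for every amenable group.

\begin{thm}\label{thm:sep}
Sparse separation implies the URP.
\end{thm}

The plan is that of Naryshkin \cite{Nar24}: first make the number of open sets independent of the error, and then run a tiling algorithm. For the first step we use the color reduction of Cole and Vishkin \cite{CV86} and Linial \cite{Lin92}. Call a set $U$ \emph{$k$-free} if $U\cap kU=\emptyset$.

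\begin{lem}\label{lem:color}
Suppose the action has sparse separation. For every $k\ne e$ and $\delta>0$ there are $2^{16}$ pairwise disjoint $k$-free open sets whose union has a complement of capacity less than $6\delta$.
\end{lem}

\begin{proof}
Take a record $\Phi$ for $k$ and $\delta$. There is a $\Phi$-closed set $Z$ with $\ocap(X\setminus Z)<\delta$ on which $\Phi$ separates $x$ and $kx$. It is covered by finitely many $k$-free $\Phi$-open sets. Put $n_j=2^{2^{j+4}}$. We show that a cover by $n_j$ such sets, with $j\ge1$, can be replaced by a cover by $n_{j-1}$ such sets, after removing from $Z$ a $\Phi$-open set of capacity less than $2\delta/j^2$.

Let $r=j^2$, and take $f_i$ and $C_i$ as in Remark \ref{rem:round}. Put $A(x)=\{i:x\in C_i\}$. The sets $A(x)$ and $A(kx)$ are disjoint. The $\Phi$-closed set $\{x:|A(x)|>r\}$ has capacity less than $\delta/r$. So, after a removal as above, we have $|A(x)|\le r$ and $|A(kx)|\le r$ on $Z$.

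There is a family $\mathcal I$ of at most $n_{j-1}$ subsets of $\{1,\dots,n_j\}$ with the following property: for any disjoint sets $A,A'$ of size at most $r$, some $I\in\mathcal I$ contains $A$ and misses $A'$. Indeed, there are at most $(n_j+1)^{2r}$ such pairs, and a uniformly random $I$ works for a given pair with probability at least $4^{-r}$. Hence $2r4^r2^{j+4}$ independent choices work for all pairs with positive probability. This number is at most $2^{2j^2+3j+5}\le n_{j-1}$.

For $I\in\mathcal I$ define
$$
U_I=\Big\{x\in\bigcup_i\{f_i>0\}:A(x)\subseteq I,\ A(kx)\cap I=\emptyset\Big\}.
$$
These sets are $\Phi$-open and cover the new $Z$. They are $k$-free, because $A(x)\neq\emptyset$ on $U_I$.

Iterating, we reach a cover by $n_0=2^{16}$ sets, having removed a set of capacity less than $2\delta\sum_jj^{-2}<4\delta$. The sets $O_i$ of Remark \ref{rem:round} for this cover are as required.
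\end{proof}

\begin{proof} (of Theorem \ref{thm:sep})
Let $\Xi$ be the space of families $\sigma=(\sigma_k)_{k\ne e}$ of maps $\sigma_k:G\to\{1,\dots,2^{16}\}$ satisfying $\sigma_k(kg)\ne\sigma_k(g)$ for all $g$. It is compact and zero-dimensional, and $(\gamma\sigma)_k(g)=\sigma_k(g\gamma)$ defines a free action. Each value is constrained by at most two others. Hence every finite partial assignment obeying the constraints extends to a point of $\Xi$.

Fix $K$ and $\e$. By Theorem \ref{thm:KS} and \eqref{eq:dini}, $\Xi$ has a castle $(T_a,V_a)$ with clopen bases, $(K,\e)$-invariant shapes, and remainder of capacity less than $\e$. Limits of averages over F\o lner sets are invariant measures. So there is a finite $\Omega\subseteq G$ such that, for every $\sigma\in\Xi$, at least $(1-\e)|\Omega|$ of the points $\omega\sigma$ $(\omega\in\Omega)$ lie in the castle. Choose finite sets $K'$ and $E$ such that membership in each $V_a$ depends only on the values $\sigma_k(g)$ with $(k,g)\in K'\times E$. Put
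$$
T=\bigcup_aT_a,\qquad E_1=ET^{-1}T,\qquad E_2=E_1T^{-1}\Omega.
$$

Apply Lemma \ref{lem:color} to each $k\in K'$. We get an open set $X_1$ with $\ocap(X\setminus X_1)<\e/|E_2|$, and locally constant colorings $c_k$ of $X_1$ such that $c_k(kx)\ne c_k(x)$ whenever both sides are defined. Let $V_a'$ be the open set of those $x$ such that $E_1x\subseteq X_1$ and $(c_k(gx))_{(k,g)\in K'\times E}$ is the restriction of a point of $V_a$.

Suppose $tx=t'x'$, where $x\in V_a'$, $x'\in V_{a'}'$, $t\in T_a$ and $t'\in T_{a'}$. Extend $(c_k(gx))_{K'\times E_1}$ to a point $\sigma\in\Xi$. Then $\sigma\in V_a$ and $t'^{-1}t\sigma\in V_{a'}$, so $(a,t)=(a',t')$. Thus $(T_a,V_a')$ is a castle.

Suppose next that $E_2y\subseteq X_1$, and extend $(c_k(gy))_{K'\times E_2}$ to $\sigma\in\Xi$. If $\omega\in\Omega$, $t\in T_a$ and $\omega\sigma\in tV_a$, then $\omega y\in tV_a'$. Integrating over $y$, we see that $\bigcup_aT_aV_a'$ has measure at least $(1-\e)^2$ for every $\mu$.
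\end{proof}

\section{Almost fixed towers}

From now on $G$ is finitely generated and the action has the marker property. A \emph{walk} is a finite sequence $(g_i)$ in $G$ with $g_{i+1}g_i^{-1}\in S$ for all $i$. We first cover most of $X$ economically by walks of a prescribed length.

\begin{lem}\label{lem:walk}
For every $N\in\N$ and $\e>0$ there are finitely many continuous functions $\beta_a:X\to[0,1]$ and walks $(g_{a,1},\dots,g_{a,N})$ with $g_{a,1}=e$ such that
\begin{enumerate}
\item[(i)] $\sum_a\mu\{\beta_a>0\}\le3/N$ for every $\mu$,
\item[(ii)] $\ocap\big(X\setminus\bigcup_{a,i}g_{a,i}\{\beta_a=1\}\big)<\e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be a $\Lambda$-marker, where $\delta=2/|\Lambda|$ is a small number to be chosen at the end, and let $\Phi=\{u\}$. Choose $R$ with $B_{R-1}\{u=1\}=X$, and consider the $\Phi$-function
$$
h(x)=\min_{g\in G}\big(|g|+R(1-u(gx))\big).
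$$
The minimum is attained at some $g\in B_R$ with $u(gx)>0$, and $|h(sx)-h(x)|\le1$ for $s\in S$. Hence if $u(x)=0$, then $h(sx)=h(x)-1$ for some $s\in S$.

For a walk $e=\gamma_0,\dots,\gamma_N$ and an integer $0\le b<12N$, consider the $\Phi$-open set $U$ of all $x$ with
$$
|h(\gamma_ix)-h(x)+i|<\tfrac14\quad(0\le i\le N),\qquad \operatorname{dist}\big(h(x),\tfrac b4+3N\Z\big)<\tfrac14.
$$
The sets $\gamma_0U,\dots,\gamma_NU$ are pairwise disjoint. Indeed, if $\gamma_ix=\gamma_{i'}x'$ with $x,x'\in U$, then $i-i'$ is at distance less than $1$ from $3N\Z$. The sets $U$ cover $\{x:u=0\text{ on }B_Nx\}$, and their number $n$ depends only on $S$ and $N$. Remark \ref{rem:round} gives disjoint open subsets $O_1,\dots,O_n$ of them whose union $O$ satisfies $\ocap(X\setminus O)<(|B_N|+1)\delta$.

Define inductively
$$
D_c=O_c\setminus B_{2N}(D_1\cup\dots\cup D_{c-1}),\qquad D=\bigcup_cD_c.
$$
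Then $O\subseteq B_{2N}D$. The translates of the sets $D_c$ along their respective walks are all pairwise disjoint, so $\mu(D)\le1/N$.

Order $S$. Give each $y\in B_{2N}D\setminus D$ the parent $sy$, where $s\in S$ is the first element that decreases $\min\{|g|:gy\in D\}$. This splits $B_{2N}D$ into trees $\Theta(x)x$ rooted at the points $x\in D$, where $\Theta(x)\subseteq B_{2N}$ is connected and contains $e$. There is $R_0$, depending only on $S$ and $N$, such that membership of $x$ in $D$ and the set $\Theta(x)$ are determined by which points of $B_{R_0}x$ lie in which $O_c$. So the sets
$$
V_\Theta=\{x\in D:\Theta(x)=\Theta,\ B_{R_0}x\subseteq O\}
$$
are open, and $(\Theta,V_\Theta)$ is a castle. It covers every $y$ with $B_{R_0+2N}y\subseteq O$. If $\delta$ is small enough, its remainder has capacity less than $\e$. By \eqref{eq:dini}, this stays true when $V_\Theta$ is replaced by $\{\beta_\Theta=1\}$, for suitable continuous $\beta_\Theta:X\to[0,1]$ vanishing off $V_\Theta$.

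A depth-first traversal covers $\Theta$ by at most $2|\Theta|/N+1$ walks $(\gamma_1,\dots,\gamma_N)$ in $\Theta$. For each of them take $\beta_a(x)=\beta_\Theta(\gamma_1^{-1}x)$ and $g_{a,i}=\gamma_i\gamma_1^{-1}$. Then (ii) holds, and
\[
\sum_a\mu\{\beta_a>0\}\le\frac2N\sum_\Theta|\Theta|\mu(V_\Theta)+\mu(D)\le\frac3N.\qedhere
\]
\end{proof}

Fix $k\ne e$. By freeness there are continuous functions $\psi_1,\dots,\psi_d:X\to[0,1]$ such that each set $\{\psi_c>0\}$ is $k$-free and $\max_c\psi_c=1$. For a record $\Phi$, define the continuous pseudometric
$$
\rho_\Phi(x,x')=\sup_{\varphi\in\Phi,\ g\in G}2^{-|g|}\,|\varphi(gx)-\varphi(gx')|,
$$
with $\rho_\emptyset=0$. It is positive exactly when $\Phi$ separates $x$ and $x'$, and
\begin{equation}\label{eq:lip}
\rho_\Phi(gx,gx')\le2^{|g|}\rho_\Phi(x,x').
\end{equation}

Here is the basic construction. The first inequality in (b) says that the conjugate $h_i$ almost fixes everything recorded before step $i$. The second says that it moves something recorded by the end of step $i$.

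\begin{lem}\label{lem:scan}
Let $\Phi_0$ be a record, $\beta:X\to[0,1]$ a continuous function, and $J\in\N$. Let $g_1,\dots,g_m\in B_N$ and $\eta_1,\dots,\eta_m\in(0,1]$, and put $h_i=g_i^{-1}kg_i$. Then there are records $\Phi_0\subseteq\Phi_1\subseteq\dots\subseteq\Phi_m$ such that
$$
\sum_{\varphi\in\Phi_m\setminus\Phi_0}\mu\{\varphi>0\}\le2dJ\,\mu\{\beta>0\}\quad\text{for every }\mu,
$$
and such that for each $x$ with $\beta(x)=1$ one of the following holds, where $\rho_i=\rho_{\Phi_i}$:
\begin{enumerate}
\item[(a)] $\Phi_m$ separates $g_ix$ and $kg_ix$ for all $i$;
\item[(b)] there are $J$ indices $i$ with
$$
\rho_{i-1}(x,h_ix)<2^{N+2}\eta_i\qquad\text{and}\qquad\rho_i(x,h_ix)\ge2^{-N}\eta_i.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Given $\Phi_{i-1}$, define
\begin{align*}
s_i(x)&=\rho_{i-1}(g_ix,kg_ix), & v_i(x)&=\chi\big(s_i(x)/2\eta_i\big),\\
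\alpha_i(x)&=\beta(x)\,\chi\Big(\frac1J\sum_{j<i}v_j(x)\Big), & w_i(g_ix)&=\alpha_i(x)\,\chi\big(s_i(x)/\eta_i\big).
\end{align*}
Let $\Phi_i$ consist of $\Phi_{i-1}$ and the functions $w_i\psi_1,\dots,w_i\psi_d$.

If $w_i(g_ix)>0$, then $\beta(x)>0$, $v_i(x)=1$ and $\sum_{j<i}v_j(x)<2J$. For a given $x$ this happens for at most $2J$ indices. Integrating gives the stated estimate.

Next we claim that
$$
\alpha_i(x)=1\ \Longrightarrow\ \rho_i(g_ix,kg_ix)\ge\eta_i.
$$
This is clear if $s_i(x)\ge\eta_i$. Otherwise $w_i(g_ix)=1$, so some $w_i\psi_c$ equals $1$ at $g_ix$ and $0$ at $kg_ix$.

Now let $\beta(x)=1$. If fewer than $J$ indices have $v_i(x)>0$, then $\alpha_i(x)=1$ for all $i$, and (a) holds. Otherwise the first $J$ such indices have $\alpha_i(x)=1$ and $s_i(x)<4\eta_i$. Then (b) follows from \eqref{eq:lip}.
\end{proof}

For groups of subexponential growth, multiplying the conjugates in (b) already rules that alternative out.

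\begin{prop}\label{prop:subexp}
If $G$ has subexponential growth, then the action has sparse separation.
\end{prop}

\begin{proof}
Fix $k$ and $\e$. By the growth assumption there are $N$ and $J$ with
$$
6dJ/N<\e\qquad\text{and}\qquad2^J>|B_\ell|,\quad\text{where }\ell=(2+|k|)N.
$$
Take $\beta_a$ and $g_{a,i}$ from Lemma \ref{lem:walk}. For each $a$ apply Lemma \ref{lem:scan} to $\beta_a$ and its walk, with $\Phi_0=\emptyset$, $\eta_1=1$ and $\eta_{i+1}=\eta_i/(9N2^{\ell+2N})$. The union of the resulting records has weight at most $6dJ/N$. It suffices to show that (b) never occurs.

Fix $a$ and omit it from the notation. For $b_1<\dots<b_r$ we have
$$
h_{b_1}\cdots h_{b_r}=g_{b_1}^{-1}\,k\,(g_{b_1}g_{b_2}^{-1})\,k\cdots k\,g_{b_r}.
$$
Since $(g_i)$ is a walk starting at $e$, such an increasing product has length at most $\ell$.

Suppose (b) holds at $x$ for a set $I$ of $J$ indices. Since $2^J>|B_\ell|$, two different subsets of $I$ have the same increasing product. Cancelling the common initial factors gives $h_ip=p'$, where $i\in I$ and $p,p'$ are increasing products of elements $h_b$ with $b\in I$ and $b>i$. For such $b$ we have
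$$
\rho_i(h_bx,x)\le\rho_{b-1}(h_bx,x)<2^{N+2}\eta_{i+1}.
$$
Remove the factors of $p$ and $p'$ one at a time from the right, and use \eqref{eq:lip}. This shows that $\rho_i(h_ipx,h_ix)$ and $\rho_i(p'x,x)$ are both at most $N2^{\ell+N+2}\eta_{i+1}$. Hence
$$
\rho_i(x,h_ix)\le8N2^{\ell+N}\eta_{i+1}<2^{-N}\eta_i,
$$
which contradicts (b).
\end{proof}

\section{An isoperimetric inequality}

In a group of exponential growth, alternative (b) can occur. We will then repeat the construction in several rounds, and show that each round which ends in (b) forces F\o lner sets to be exponentially larger. The inequality in this section is modelled on Erschler's lower bound for the F\o lner function of a wreath product \cite{Ers03}. Since there is no product structure here, we prove it by a compression argument.

Let $F\subseteq G$ be finite, let $\Sigma\subseteq G$ be finite and symmetric, and put
$$
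b=|\{(f,\gamma)\in F\times\Sigma:\gamma f\notin F\}|.
$$
A \emph{congruence} is an equivalence relation $\sim$ on $F$ such that $f\sim f'$ implies $\gamma f\sim\gamma f'$ whenever $\gamma\in\Sigma$ and $\gamma f,\gamma f'\in F$. If $q$ is a class and $\gamma f\in F$ for some $f\in q$, we write $\gamma\cdot q$ for the class of $\gamma f$. Otherwise $\gamma\cdot q$ is undefined. Since $\Sigma$ is symmetric, $q\mapsto\gamma\cdot q$ is injective on its domain. A set of classes is \emph{closed} if $\gamma\cdot q$ is defined and belongs to it, for each of its members $q$ and each $\gamma\in\Sigma$.

\begin{prop}\label{prop:iso}
Let $\sim_0,\dots,\sim_T$ be congruences, each refining the previous one. Let $0=t_0<t_1<\dots<t_L=T$, where $L\ge\log^*|F|$, and call the interval $(t_{j-1},t_j]$ \emph{round $j$}. Let $H\ge64$, and for $1\le t\le T$ let $A_t$ be a union of $\sim_t$-classes. Suppose
\begin{enumerate}
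\item[(1)] every nonempty closed set of $\sim_0$-classes has at least $H$ members,
\item[(2)] if $t$ is in round $j$, then $A_t$ is contained in one $\sim_{t_{j-1}}$-class,
\item[(3)] for each $\sim_t$-class $q\subseteq A_t$ there is $\gamma_q\in\Sigma$ such that $\gamma_q\cdot q$ is defined, differs from $q$, and lies in the same $\sim_{t-1}$-class as $q$.
\end{enumerate}
Then the set $W=\bigcap_{j=1}^L\bigcup_{t_{j-1}<t\le t_j}A_t$ satisfies
$$
|W|\le2^L\big(Hb+b+2H^{-1/2}|F|\big).
$$
\end{prop}

\begin{proof}
Remove from each $A_t$ the earlier sets of the same round. This preserves the hypotheses and $W$, so we may assume that the sets within a round are disjoint. Let $\sim_{T+1}$ be equality, and write $[f]_t$ for the $\sim_t$-class of $f$.

We construct partitions $\hp_{T+1},\hp_T,\dots,\hp_0$ of $F$, each refining the one before, such that a part of $\hp_t$ meets each $\sim_t$-class at most once. Once $\hp_t$ is known, we say that $(f,\gamma)$ is \emph{$t$-internal} if $\gamma\cdot[f]_t$ is defined and meets the part of $\hp_t$ containing $f$. We say that $f$ is \emph{$t$-good} if $f\in A_t$ and $(f,\gamma_{[f]_t})$ is $t$-internal. No point is $(T+1)$-good.

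Start with $\hp_{T+1}=\{F\}$. Given $\hp_t$, for each $P\in\hp_t$ and each $\sim_{t-1}$-class $c$, number the points of $P\cap c$ by $1,2,\dots$. If some of these points are not $t$-good, give the number $1$ to one of those. The parts of $\hp_{t-1}$ are the nonempty sets consisting of all points of a given $P$ with a given number. We make three observations.

\medskip
\noindent(A) \emph{If $q$ is a $\sim_t$-class and $\gamma\in\Sigma$, then at least $|\{f\in q:\gamma f\in F\}|$ points $f\in q$ have $(f,\gamma)$ $t$-internal.}

This is clear for $t=T+1$. Let $P\in\hp_t$ and let $c$ be a $\sim_{t-1}$-class with $\gamma\cdot c$ defined. The points $f\in P\cap c$ with $(f,\gamma)$ $t$-internal inject into $P\cap(\gamma\cdot c)$. So their number is at most $\min(|P\cap c|,|P\cap(\gamma\cdot c)|)$. This minimum is exactly the number of $f\in P\cap c$ with $(f,\gamma)$ $(t-1)$-internal. Summing over $P$ gives (A) by downward induction.

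\medskip
\noindent(B) \emph{At least half of the $t$-good points of $P\cap c$ receive a number greater than $1$.}

If there is a $t$-good point, then $|P\cap c|\ge2$ by (3). The claim now follows from the numbering rule. We call the $t$-good points with a number greater than $1$ \emph{marked}.

\medskip
\noindent(C) \emph{Let $s\le t$, $P\in\hp_t$, $P'\in\hp_s$ and $P'\subseteq P$. If the points of $P'$ received a number greater than $1$ in $m$ of the steps from $\hp_t$ to $\hp_s$, then $|P\cap[f]_s|\ge2^m$ for all $f\in P'$.}

This follows by downward induction on $s$. Suppose $f$ receives the number $i$ inside a part $P''\in\hp_{s+1}$. Then $[f]_s$ contains at least $i$ points of $P''$, and they lie in distinct $\sim_{s+1}$-classes.

\medskip
Put $H_0=H$ and $H_j=2^{\sqrt{H_{j-1}}}$. The numbers $y_j=\sqrt{H_j}/4$ satisfy $y_0\ge2$ and $y_j\ge2^{y_{j-1}}$. Hence $H_j\ge H$ for all $j$, and $H_L>\tow(L)\ge|F|$. Call a part of $\hp_{t_j}$ \emph{small} if it has fewer than $H_j$ points. Let $W_j$ be defined like $W$ using only the first $j$ rounds, with $W_0=F$. It is a union of $\sim_{t_j}$-classes. Let $z_j$ be the number of points of $W_j$ in small parts of $\hp_{t_j}$. Then $z_L=|W|$.

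By (1), each small part of $\hp_0$ contains a point $f$ with some $(f,\gamma)$ not $0$-internal. By (A) there are at most $b$ such pairs. Thus $z_0\le Hb$.

Now let $j\ge1$. By (A) and disjointness, all but at most $b$ of the points counted by $z_j$ are $t$-good for their index $t$ in round $j$. For $t$ in round $j$, each set $P\cap c$ in (B) lies in a single part of $\hp_{t_j}$, and is either inside $W_{j-1}$ or disjoint from it. So (B) gives
$$
z_j\le b+2z_j',
$$
where $z_j'$ is the number of points of $W_{j-1}$ which are marked in round $j$ and lie in small parts of $\hp_{t_j}$.

At most $z_{j-1}$ of these points lie in small parts of $\hp_{t_{j-1}}$. The number of other parts of $\hp_{t_{j-1}}$ is at most $|F|/H_{j-1}$. Let $P'$ be one of them, contained in a small part of $\hp_{t_j}$. By (2), $P'$ meets each $A_t$ of round $j$ at most once, so its marked points are marked at distinct steps. By (C) there are at most $\log_2H_j=\sqrt{H_{j-1}}$ of them. Therefore
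$$
z_j\le2z_{j-1}+b+2H^{-1/2}|F|,
$$
and the result follows by iterating.
\end{proof}

\section{A Rokhlin type theorem}

\begin{prop}\label{prop:tower}
If $\liminf_n\log^*\Fol(n)/\log\log n=0$, then the action has sparse separation.
\end{prop}

\begin{proof}
Fix $k\ne e$ and $\e>0$, and let $d$ be as in Section 4.

\medskip
\noindent\emph{Step 1: the parameters.} For large $n$, let $N$ be the largest integer with $|B_{2N+|k|}|^8\le n$. Then $N\ge c\log n$ for a constant $c>0$. Let $F$ be a set realizing $\Fol(n)$, and let $L=\log^*|F|$. By hypothesis we can choose $n$ so that $N\ge3$ and
\begin{equation}\label{eq:L}
5(1+2d)^L/N<\e.
\end{equation}
Put
$$
R=2N+|k|,\qquad\Sigma=B_R,\qquad M=|\Sigma|,\qquad H=M^4.
$$
Since $|\gamma F\setminus F|\le|\gamma||F|/n$ and $R\le M$, the number $b$ of Section 5 satisfies $b\le M^{-6}|F|$.

Let $\beta=\max_a\beta_a$, with $\beta_a$ from Lemma \ref{lem:walk}. Then
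$$
\ocap\{\beta>0\}\le3/N,\qquad\ocap\big(X\setminus B_N\{\beta=1\}\big)<\e.
$$
Let $u$ be a $\Lambda$-marker with $|\Lambda|=H$. Choose $R_1$ with $\Lambda\subseteq B_{R_1}$ and $B_{R_1}\{u=1\}=X$. Finally put $C=2^{N+2}(2+2^R)^{|F|}$, and choose numbers $1\ge\eta_1>\eta_2>\dots>0$ with
\begin{equation}\label{eq:eta}
2\cdot9^{R_1}C\eta_1<2^{-R_1},\qquad C\eta_{t+1}<2^{-N}\eta_t.
\end{equation}

\medskip
\noindent\emph{Step 2: the record.} We build records $\{u\}=\Phi_0\subseteq\Phi_1\subseteq\dots\subseteq\Phi_T$ in $L$ rounds, with round $j$ ending at time $t_j$, and $t_0=0$. We write $\rho_t=\rho_{\Phi_t}$. We arrange that
$$
\wt(\Phi_{t_j})<\delta_j:=\frac{4(1+2d)^j-3}{N},
$$
which is true for $j=0$.

Suppose $j-1$ rounds are done, and put $s=t_{j-1}$. Cover $X$ by $\Phi_s$-open sets $U_l$ of $\rho_s$-diameter less than $\eta_{s+1}$. Take $f_l$ and $C_l$ from Lemma \ref{lem:gp} and Remark \ref{rem:round}, with $Z=X$ and $\delta=\delta_{j-1}$. By \eqref{eq:dini} there is $\tau>0$ with $\ocap\big(\sum_l1_{\{|f_l|\le\tau\}}\big)<\delta_{j-1}$. Choose continuous functions $a_l:X\to[0,1]$ which equal $1$ on $C_l$ and vanish outside
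$$
U_l\cap\{f_l>-\tau\}\cap\bigcap_{i<l}\{f_i<\tau\}.
$$
Then $\max_la_l=1$ and $\sum_l1_{\{a_l>0\}}\le1+\sum_l1_{\{|f_l|\le\tau\}}$. Consequently
$$
\sum_l\mu\{\beta a_l>0\}\le3/N+\delta_{j-1}\quad\text{for every }\mu.
$$

Now apply Lemma \ref{lem:scan} for $l=1,2,\dots$ in turn. Each time use the function $\beta a_l$, the value $J=1$ and an enumeration of $B_N$. Start from the record obtained so far, and use the next $|B_N|$ numbers $\eta_t$. This completes round $j$, and
$$
\wt(\Phi_{t_j})<\delta_{j-1}+2d\,(3/N+\delta_{j-1})=\delta_j.
$$
In particular $\wt(\Phi_T)<\e$ by \eqref{eq:L}.

Each time $t$ comes with a conjugate $h_t\in\Sigma$ of $k$, and with the function $a_l$ that was in use. Let $X_t$ be the set of $x$ with
$$
a_l(x)>0,\qquad\rho_{t-1}(x,h_tx)<2^{N+2}\eta_t,\qquad\rho_t(x,h_tx)\ge2^{-N}\eta_t.
$$
Let $E$ be the closed set of those $x$ with $\beta(x)=1$ such that $\Phi_T$ fails to separate $gx$ and $kgx$ for some $g\in B_N$. If $x\in E$, then in each round some $\beta a_l$ equals $1$ at $x$, and alternative (a) of Lemma \ref{lem:scan} fails. So $x$ belongs to some $X_t$ in every round.

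\medskip
\noindent\emph{Step 3: the congruences.} Fix $x\in X$. For $0\le t\le T$, let $\sim_t$ be the smallest congruence on $F$ containing all pairs $(f,f')$ with $\rho_t(fx,f'x)<2^{N+2}\eta_{t+1}$. Each of these congruences refines the previous one.

The relation $\sim_t$ is obtained from equality by fewer than $|F|$ mergers of two classes. Each merger is along a generating pair, or along a pair $(\gamma f,\gamma f')$ with $\gamma\in\Sigma$ and $f,f'$ already in one class. Suppose that before a merger all classes have $\rho_t$-diameter at most $D$, where $D\ge2^{N+2}\eta_{t+1}$. By \eqref{eq:lip}, they have diameter at most $(2+2^R)D$ afterwards. Hence
\begin{equation}\label{eq:diam}
f\sim_tf'\ \Longrightarrow\ \rho_t(fx,f'x)\le C\eta_{t+1}.
\end{equation}

Let $A_t$ be the union of the classes $[f]_t$ over all $f\in F$ with $fx\in X_t$ and $h_tf\in F$. We check the hypotheses of Proposition \ref{prop:iso}. Condition (2) holds by the bound on the diameter of $U_l$. For (3), let $f$ be as just described. Then $f\sim_{t-1}h_tf$ by definition, while $f\not\sim_th_tf$ by \eqref{eq:diam} and \eqref{eq:eta}.

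For (1), suppose there is a nonempty closed set of fewer than $H$ classes of $\sim_0$. Take $f$ in one of these classes. Starting from $[f]_0$, we can follow any word in $S$ inside the closed set. By \eqref{eq:lip}, \eqref{eq:diam} and induction on $r$, a word of length $r$ representing $\gamma$ leads to a class all of whose points $f'$ satisfy
$$
\rho_0(f'x,\gamma fx)\le3^rC\eta_1.
$$
Choose $g\in B_{R_1}$ such that $z=gfx$ has $u(z)=1$. For two distinct $\lambda,\lambda'\in\Lambda$, the chosen shortest words for $\lambda g$ and $\lambda'g$ lead to the same class. Thus $\rho_0(\lambda z,\lambda'z)\le2\cdot9^{R_1}C\eta_1$. But $u(z)=1$ and $u(\lambda^{-1}\lambda'z)=0$, so $\rho_0(\lambda z,\lambda'z)\ge2^{-R_1}$. This contradicts \eqref{eq:eta}.

\medskip
\noindent\emph{Step 4: counting.} Every $f\in F$ with $fx\in E$ and $\Sigma f\subseteq F$ lies in the set $W$ of Proposition \ref{prop:iso}. Therefore
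$$
|\{f\in F:fx\in E\}|\le b+2^L\big(Hb+b+2H^{-1/2}|F|\big)\le5\cdot2^LM^{-2}|F|.
$$
Integrating over $x$ gives $\ocap(E)\le5\cdot2^LM^{-2}$. By \eqref{eq:L},
$$
\ocap(B_NE)\le5\cdot2^L/M\le5\cdot2^L/N<\e.
$$
The record $\Phi_T$ separates $y$ and $ky$ for every $y\in B_N\{\beta=1\}\setminus B_NE$. So it does so outside a set of capacity less than $2\e$. Since $\e$ was arbitrary, the proof is complete.
\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be an infinite finitely generated amenable group, acting freely on a compact metrizable space $X$ with the marker property. Suppose that $G$ has subexponential growth, or that
$$
\liminf_{n\to\infty}\frac{\log^*\Fol(n)}{\log\log n}=0.
$$
Then the action has the URP. In particular this holds if the action is free and minimal.
\end{thm}

\begin{proof}
The action has sparse separation by Proposition \ref{prop:subexp} or Proposition \ref{prop:tower}. It has the URP by Theorem \ref{thm:sep}. For a free minimal action, every sufficiently small nonempty open set witnesses the marker property.
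\end{proof}

\begin{rem}\label{rem:limit}
Each round multiplies our bound on the weight by about $1+2d$, because the functions $a_l$ overlap on a set as large as the weight already spent. This is why the number of rounds, $\log^*|F|$, has to be controlled. We do not know whether the loss can be avoided. Finite generation is used in Lemma \ref{lem:walk} and in checking hypothesis (1) of Proposition \ref{prop:iso}.
\end{rem}

\section{Example: Wreath products}

Say that a finitely generated amenable group is of \emph{finite height} if, for some finite generating set, its F\o lner function is bounded by a fixed iterate of the exponential function. Then $\log^*\Fol(n)\le\log^*n+O(1)$, so Theorem \ref{thm:main} applies whenever the group is infinite. F\o lner functions can grow arbitrarily fast, even among groups of intermediate growth \cite{Ers06}. So neither of the two hypotheses of the theorem implies the other. The following standard estimates give many groups of finite height.

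\begin{prop}
\begin{enumerate}
\item[(1)] If $|B_r|\le\exp(Cr^\alpha)$ for some $C>0$, some $0<\alpha<1$ and all $r\geq1$, then $G$ is of finite height.
\item[(2)] If $A$ and $B$ are of finite height, then so is $A\wr B$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $r_n=\lceil(2Cn)^{1/(1-\alpha)}\rceil$. Then $(1+1/n)^{r_n}\ge\exp(Cr_n^\alpha)$, so some $r<r_n$ has $|B_{r+1}|\le(1+1/n)|B_r|$. Hence $\Fol(n)\le\exp(Cr_n^\alpha)$.

(2) After taking inverses we may work with right multiplication. Let $F_A$ and $F_B$ realize $\Fol_A(n)$ and $\Fol_B(n)$. Consider the pairs $(\xi,b)$ with $b\in F_B$, where $\xi$ takes values in $F_A$ on $F_B$ and is trivial elsewhere. Each standard generator moves at most a fraction $1/n$ of this set outside it. Thus $\Fol_{A\wr B}(n)\le\Fol_B(n)\Fol_A(n)^{\Fol_B(n)}$.
\end{proof}

\begin{example}
Let $\Gamma$ be the first Grigorchuk group, which satisfies the bound in (1) \cite{Gri84}. Let $G$ be an infinite group obtained from $\Gamma$, finite groups and finitely generated nilpotent groups by finitely many wreath products. For instance, $G$ may be $\Gamma$, $\Gamma\wr\Z$ or $\Gamma\wr(\Gamma\wr\Gamma)$. Then every free minimal action of $G$ on a compact metrizable space has the URP, and it has the small boundary property if and only if its mean dimension is zero.
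\end{example}

\end{document}
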